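\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\sE}{\mathsf E}
\newcommand{\sm}{\mathsf m}
\newcommand{\sw}{\mathsf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
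\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Attracting double dimers]{Attracting double dimers: exponential decay of loops at every positive coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{double-dimer model, synchronization, nesting, conformal loop ensemble, mass generation}

\begin{abstract}
We consider two dimer covers of a planar bipartite graph, coupled by a factor $e^\lambda$ for each common edge. For $\lambda=0$ this is the double-dimer model, whose loops on the square lattice converge to $\CLE_4$. We prove that for every $\lambda>0$ the diameters of the loops have exponential tails and the expected number of loops around a point is bounded, uniformly over all graphs of bounded geometry and all edge weights. This confirms, for planar domains, the prediction of Wilkins and Powell that an infinitesimal attraction synchronizes the two covers. We also prove that macroscopic loops survive in the $L\times L$ square as long as $|\lambda|\le c/\log L$. Thus the correlation length on the square lattice is $\exp(\lambda^{-1+o(1)})$ as $\lambda\to0+$.
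\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two dimer covers of a planar bipartite graph, drawn on top of each other, form a collection of disjoint simple loops and doubled edges. When the covers are independent, this is the double-dimer model. On the square lattice its height function converges to the Gaussian free field \cite{Ken00,Ken01}, and Kenyon predicted that its loops converge to the conformal loop ensemble $\CLE_4$. Probabilities of topological events were shown to converge in \cite{Ken14,Dub,BC,BW}. Basok and Izyurov \cite{BI} proved that, at mesh size $\delta$, the number of loops around a point has mean $\pi^{-2}\log\delta^{-1}+O(1)$ and Gaussian fluctuations, and they identified the limit of the nesting field. Convergence of the loops as curves has recently been obtained in the half-plane \cite{OAIdd} and in several other settings \cite{Li1,Li2}.

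These results rest on determinantal formulas, which are lost as soon as the two covers interact. One would like to know whether they describe a stable phase. For a single cover, the Gaussian free field is known to survive a weak local interaction \cite{GMT}. For a pair of covers, the simplest interaction rewards common edges. Given a finite bipartite graph $G$ with positive edge weights and at least one dimer cover, put
\begin{equation}\label{eq:model}
\PP_\lambda[D_1,D_2]\ \propto\ e^{\lambda|D_1\cap D_2|}\,\sw(D_1)\sw(D_2)\ \propto\ e^{-\frac\lambda2|D_1\triangle D_2|}\,\sw(D_1)\sw(D_2),
\end{equation}
where $\sw(D)$ is the product of the weights of the edges of $D$. Each loop still has weight $2$, and each edge of a loop is charged $e^{-\lambda/2}$. For very large $\lambda$ a Peierls argument shows that the loops are small.

The model \eqref{eq:model} was studied by Wilkins and Powell by means of field theory and simulations. On the cubic lattice they found a transition at a positive coupling to a \emph{synchronized} phase, in which both covers keep fluctuating but do so together \cite{WP1}. On the square lattice they arrived at the surprising prediction that the critical coupling is zero \cite{WP2}. In other words, the double-dimer model should lie exactly on a phase boundary. Our main result proves this, and shows that the effect depends neither on the lattice, nor on the weights, nor on the shape of the domain.

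Say that $G$ is \emph{$m$-bounded} if it is drawn in the plane without crossings, its edges are straight segments of length at most $1$, and every unit disc contains at most $m$ midpoints of edges. For points $u,v$ not on $G$, let $N(u,v)$ be the number of loops surrounding both of them, and let $N(u)=N(u,u)$. Let $h$ be the difference of the height functions of $D_1$ and $D_2$.

\begin{thma}\label{thm:main}
For every $m$ there is $C>0$ such that the following holds. Let $\lambda>0$, and put
\[
\eps=\min(\lambda,1),\qquad \xi=\exp\bigl(C\eps^{-1}\log(2/\eps)\bigr).
\]
Then, on every $m$-bounded graph with arbitrary positive edge weights:
\begin{enumerate}
\item for every edge $e$ and $R>0$ we have $\PP_\lambda[e\text{ lies on a loop of diameter at least }R]\le 2e^{-R/\xi}$;
\item for all $u,v$ we have $\EE_\lambda N(u,v)=\EE_\lambda[h(u)h(v)]\le\xi e^{-|u-v|/\xi}$;
\item for all $u$ we have $\EE_\lambda N(u)=\Var_\lambda h(u)\le C\eps^{-2}\log(2/\eps)$.
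\end{enumerate}
\end{thma}

The theorem applies to domino and lozenge tilings of arbitrary regions, to periodic weights, and to isoradial graphs with bounded angles. In a bounded domain of $\delta\ZZ^2$, for any fixed $\lambda>0$, the largest loop has diameter $O(\delta\log\delta^{-1})$ with high probability. Hence the $\CLE_4$ limit disappears, and the logarithmic nesting of \cite{BI} is replaced by a bounded one.

The length $\xi$ is enormous for small $\lambda$. Our second result shows that this is a property of the model: on the square lattice the loops do not shrink before an exponentially large scale.

\begin{thma}\label{thm:lower}
There is $c>0$ such that for all large even $L$ and all real $\lambda$ with $|\lambda|\le c/\log L$, in the square $\{1,\dots,L\}^2$ with unit weights the expected number of loops of diameter at least $cL$ is at least $c$.
\end{thma}

Let $\xi(\lambda)$ be the smallest $\xi$ for which assertion (1) of Theorem~\ref{thm:main} holds in all these squares. Theorem~\ref{thm:lower} with $L\approx e^{c/\lambda}$ gives $4L^2e^{-cL/\xi(\lambda)}\ge c$. Therefore, for small $\lambda>0$,
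\begin{equation}\label{eq:xi}
\frac{c'}{\lambda}\le\log\xi(\lambda)\le\frac{C'}{\lambda}\log\frac1\lambda .
\end{equation}
Such an essential singularity is the signature of a marginally relevant perturbation. The same mechanism is expected to produce the spin gap of attracting fermions in one dimension \cite{LE}.

Let us describe the proof of Theorem~\ref{thm:main}. It is not perturbative and uses no information on the dimer model at $\lambda=0$. Our starting point is Kenyon's Kasteleyn determinant twisted by a matrix connection \cite{Ken14}, which is used in \cite{Dub,BI} with monodromies at a few punctures. We put an independent random element of $\SU(2)$ on \emph{every} edge. A doubled edge does not feel it, while each edge of a loop is multiplied by its mean, so that averaging produces exactly \eqref{eq:model}. For $\SU(2)$ connections the determinant is nonnegative. We thus obtain a probability measure on connections, in which the dimers appear only through a gauge invariant density. No other property of this density is used, which explains the uniformity of the result.

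Along gauge orbits this measure is an $\SU(2)$ spin system in an arbitrary frozen connection. Polyakov \cite{Pol} predicted that planar spin systems with non-abelian symmetry are always massive, and for the $O(N)$ models this was proved recently in \cite{OAIon,DHY,Short}. The last of these works proceeds, as we do, by controlling a stiffness across scales. Those theorems are stated for ferromagnetic couplings, whereas our system is arbitrarily frustrated, so we prove what we need from scratch. The idea is that the current of one $U(1)$ subgroup is conserved, but it is also charged under another $U(1)$ subgroup. Its correlations therefore contain a Gaussian spin-wave factor, as in the bound of McBryan and Spencer \cite{MS}. We show that these two facts force the stiffness to vanish on large scales. We then obtain exponential decay by iterating a local Ward identity, in the spirit of Aizenman and Simon \cite{AS}.

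Theorem~\ref{thm:lower} is proved by the fermionic renormalization group method, which goes back to \cite{GK,FMRS} and was brought to dimers in \cite{GMT}. Since we need only $c/|\lambda|$ steps, no beta function has to be computed, and the argument can be given in full.

Three natural questions are left open. We do not remove the factor $\log(1/\lambda)$ from \eqref{eq:xi}, although we expect it to be superfluous. We say nothing about a fixed repulsive coupling $\lambda<0$. Finally, planarity is used to match the determinant with the loop model, so Theorem~\ref{thm:main} does not cover the torus.

\subsection*{Organization of the paper}
In Section~\ref{sec:rep} we express the height correlations of \eqref{eq:model} through a random connection. In Section~\ref{sec:decay} we study this connection, and Theorem~\ref{thm:main} is proved in Section~\ref{subsec:proof1}. Section~\ref{sec:rg}, which is independent of Section~\ref{sec:decay}, is devoted to Theorem~\ref{thm:lower}. Constants $c,C>0$ may change from line to line. They depend only on $m$ in Sections~\ref{sec:rep} and~\ref{sec:decay}, and are absolute in Section~\ref{sec:rg}.

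\section{Height function, loop statistics and a random connection}\label{sec:rep}

\subsection{Loops, currents and the height function}

Orient the edges of $D_1$ from white to black and those of $D_2$ from black to white. This orients the loops, and $h(u)$ is the sum of their winding numbers around $u$. The factor $e^{\lambda|D_1\cap D_2|}$ does not depend on the orientations, so they are independent and uniform given the unoriented configuration. As in \cite[Section~2.1]{BI}, it follows that for every real $\lambda$
\begin{equation}\label{eq:Nh}
\EE_\lambda h(u)=0,\qquad \EE_\lambda[h(u)h(v)]=\EE_\lambda N(u,v).
\end{equation}
Define the \emph{current} $J_e=\one[e\in D_1]-\one[e\in D_2]$, and write $J(\omega)=\sum_e\omega_eJ_e$. The increment of $h$ along a segment avoiding the vertices is a sum of $\pm J_e$ over the edges that it crosses, with deterministic signs.

The next bound is an analogue of the Gaussian domination of Kubo and Kishi \cite{KK}. We need it only for assertion (3) of Theorem~\ref{thm:main}.

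\begin{lemma}\label{lem:gd}
For $\lambda>0$ and real $\omega$ we have $\EE_\lambda J(\omega)^2\le\lambda^{-1}\sum_e\omega_e^2$.
\end{lemma}

\begin{proof}
Let $Z(\omega)=\sum_D\sw(D)\exp(i\sum_{e\in D}\omega_e)$, and let $\zeta_e$ be independent centered Gaussians of variance $\lambda$. Then $\EE e^{iJ(\zeta)}=e^{-\lambda|D_1\triangle D_2|/2}$ for fixed $D_1,D_2$. Hence
\[
\EE_\lambda e^{iJ(\omega)}=\frac{\EE|Z(\zeta+\omega)|^2}{\EE|Z(\zeta)|^2}
=e^{-\|\omega\|^2/2\lambda}\,\frac{\EE\bigl[|Z(\zeta)|^2e^{\zeta\cdot\omega/\lambda}\bigr]}{\EE|Z(\zeta)|^2}\ge e^{-\|\omega\|^2/2\lambda},
\]
because $|Z|^2$ is even. Replace $\omega$ by $t\omega$ and let $t\to0$.
\end{proof}

\subsection{A noise on \texorpdfstring{$\SU(2)$}{SU(2)} with a Gaussian component}

Let $\tau_a=-i\sigma_a/2$, $a=1,2,3$, where $\sigma_a$ are the Pauli matrices. This basis identifies $\mathfrak{su}(2)$ with $\RR^3$, and $\Ad_{\exp(t\tau_a)}$ becomes the rotation by the angle $t$ around the basis vector $\mathbf e_a$. Put $X_af(U)=\frac{d}{dt}f(Ue^{t\tau_a})|_{t=0}$. Densities are taken with respect to the Haar measure. Until the end of Section~\ref{sec:decay} we fix $\lambda>0$ and $\eps=\min(\lambda,1)$.

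\begin{lemma}\label{lem:noise}
There are smooth positive probability densities $p,p'$ on $\SU(2)$ such that:
\begin{enumerate}
\item $p$ is invariant under conjugation, and $\int Up(U)\,dU=e^{-\lambda/6}\Id$;
\item $p'$ is invariant under conjugation by $e^{t\tau_3}$, $t\in\RR$. If $V$ has density $p'$ and $\zeta$ is an independent centered Gaussian of variance $\eps/4$, then $e^{\zeta\tau_3}V$ has density $p$;
\item $|X_ap|\le C\eps^{-1}p$, $|X_ap'|\le C\eps^{-1}p'$ and $|X_a^2p|\le C\eps^{-2}p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ and $H'$ be the values at time $\eps/4$ of the diffusions started at $\Id$ with generators $\frac12(X_1^2+X_2^2+X_3^2)$ and $\frac12(X_1^2+X_2^2)$ respectively. The law of $H$ is conjugation invariant and $\EE H=e^{-3\eps/32}\Id$. The law of $H'$ is invariant under conjugation by $e^{t\tau_3}$. Since $X_3$ commutes with $X_1^2+X_2^2$, the variables $H$ and $e^{\zeta\tau_3}H'$ have the same mean in every irreducible representation, hence the same law.

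Let $Q$ be independent of these, with density $q(U)\propto\exp(\beta\Tr U)$. Then $\EE Q=\rho(\beta)\Id$, where $\rho$ is continuous, $\rho(0)=0$, and $1-\rho(\beta)\le C/\beta$ by Laplace's method. As $e^{-\lambda/6+3\eps/32}\le e^{-\eps/14}$, we can choose $0\le\beta\le C/\eps$ with $\rho(\beta)=e^{-\lambda/6+3\eps/32}$. Let $p(U)=\EE q(H^{-1}U)$ and $p'(U)=\EE q(H'^{-1}U)$ be the densities of $HQ$ and $H'Q$. The bounds in (3) hold for $q$, and they pass to $p,p'$ because $X_a$ commutes with left translations.
\end{proof}

\subsection{Kasteleyn operator with a random \texorpdfstring{$\SU(2)$}{SU(2)} connection}

We first transfer $G$ to the square lattice. Send each black vertex $b$ to an even site $b^*\in\ZZ^2$ and each white vertex $w$ to an odd site $w^*$, at $\ell^1$-distance at most $1$. For an edge $e=wb$, the $\ell^1$-distance between $w^*$ and $b^*$ is odd and less than $4$, so we can choose a lattice walk from $w^*$ to $b^*$ with exactly three steps. For every step of every such walk we create its own copy of the corresponding lattice edge, called a \emph{link}. A link $\ell$ is oriented from $\ell^-$ to $\ell^+$ in the positive coordinate direction. Each lattice edge carries at most $C$ links.

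A \emph{connection} $U$ assigns $U_\ell\in\SU(2)$ to each link. A gauge transformation $g:\ZZ^2\to\SU(2)$ acts by $(U^g)_\ell=g_{\ell^-}U_\ell\, g_{\ell^+}^{-1}$. Put
\[
\bp(U)=\prod_\ell p(U_\ell),\qquad S_\ell^a=\frac{X_ap}{p}(U_\ell),\qquad S_\ell=(S^1_\ell,S^2_\ell,S^3_\ell).
\]
For a finite set $\Lambda\subset\ZZ^2$, let $\Gg_\Lambda$ be the group of gauge transformations equal to $\Id$ outside $\Lambda$. We call a probability measure \emph{$\Lambda$-admissible} if it has the form $\nu(dU)=F(U)\bp(U)\,dU$ with $F\ge0$ continuous and $\Gg_\Lambda$-invariant.

\begin{lemma}\label{lem:rep}
There is a measure $\nu$, admissible for every $\Lambda$, such that
\[
|\EE_\lambda[J_eJ_{e'}]|=4\,|\nu(S^3_\ell S^3_{\ell'})|
\]
whenever $e\ne e'$ are edges of $G$, $\ell$ is a link of $e$ and $\ell'$ is a link of $e'$.
\end{lemma}

\begin{proof}
Let $K$ be a Kasteleyn matrix of $G$ with real entries, and let $\phi_{wb}$ be the ordered product of the three matrices $U_\ell^{\pm1}$ along the walk from $w^*$ to $b^*$. Let $F(U)$ be the determinant of the matrix with $2\times2$ blocks $K(w,b)\phi_{wb}$. Kenyon's formula (\cite[Theorem~2]{Ken14} and the remark following it; see also \cite[Section~2.4]{BI}) states that
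\begin{equation}\label{eq:kenyon}
F(U)=\sum_{D_1,D_2}\sw(D_1)\sw(D_2)\prod_{\text{loops }\gamma}\tfrac12\Tr\phi_\gamma ,
\end{equation}
where $\phi_\gamma$ is the holonomy around $\gamma$. In particular $F$ is gauge invariant. It is nonnegative for a reason familiar from quantum Monte Carlo \cite{WZ}. The block matrix commutes with the antilinear map acting on each copy of $\CC^2$ by $(z_1,z_2)\mapsto(-\bar z_2,\bar z_1)$, whose square is $-\Id$. Hence its non-real eigenvalues come in conjugate pairs and its real eigenvalues have even multiplicity.

Each link occurs at most once in each term of \eqref{eq:kenyon}. Replace $U_\ell$ by $U_\ell e^{-t_\ell\tau_3}$ and integrate against $\bp$. By Lemma~\ref{lem:noise}(1), a loop $\gamma$ contributes $e^{-\lambda|\gamma|/2}\cos(t(\gamma)/2)$, where $t(\gamma)$ is the signed sum of the $t_\ell$ along $\gamma$. The cosine is the average of $e^{\pm it(\gamma)/2}$ over the two orientations of $\gamma$. Thus
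\[
\int F(U)\prod_\ell p(U_\ell e^{t_\ell\tau_3})\,dU=\mathrm{const}\cdot\EE_\lambda\exp\Bigl(\frac i2\sum_\ell\pm t_\ell J_{e(\ell)}\Bigr),
\]
where the constant is positive, $e(\ell)$ is the edge to which $\ell$ belongs, and the signs are deterministic. Take $\nu\propto F\bp\,dU$ and apply $\partial_{t_\ell}\partial_{t_{\ell'}}$ at $t=0$.
\end{proof}

\section{Decay of correlations of the random connection}\label{sec:decay}

In Sections~\ref{subsec:stiff}--\ref{subsec:exp} we forget about dimers and study general admissible measures. There, distances in $\ZZ^2$ are taken in the maximum norm, $B_R(x)$ is the box of radius $R$ around $x$, and $B_R=B_R(0)$.

\subsection{Two properties of the stiffness}\label{subsec:stiff}

A \emph{$1$-form} is a finitely supported function $\omega:\ZZ^2\to\CC^2$. We regard $\omega_\mu(x)$ as its value on the edge from $x-\mathbf e_\mu$ to $x$, and write $\omega_\ell$ for its value on the edge carrying the link $\ell$. For a function $\varphi$ we put $(d\varphi)_\mu(x)=\varphi(x)-\varphi(x-\mathbf e_\mu)$. Since $p$ is conjugation invariant, for $g=e^{\varphi\tau_a}$ we have
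\begin{equation}\label{eq:shift}
p\bigl((U^g)_\ell\,e^{t\tau_a}\bigr)=p\bigl(U_\ell\,e^{(t-d\varphi_\ell)\tau_a}\bigr).
\end{equation}

Let $\nu=F\bp\,dU$ be $\Lambda$-admissible. For real $\omega$ define
\[
Z_a(\omega)=\int F(U)\prod_\ell p(U_\ell e^{\omega_\ell\tau_a})\,dU,\qquad
\kappa_a(\omega)=-\frac{d^2}{dt^2}Z_a(t\omega)\Big|_{t=0}=\sum_{\ell,\ell'}\kappa_a(\ell,\ell')\,\omega_\ell\,\overline{\omega_{\ell'}} .
\]
Here $\kappa_a(\ell,\ell')=-\nu(S^a_\ell S^a_{\ell'})$ for $\ell\neq\ell'$, and $|\kappa_a(\ell,\ell)|\le C\eps^{-2}$. The last expression extends the \emph{stiffness} $\kappa_a$ to a Hermitian form on complex $1$-forms. It need not be positive, and we will only bound it from above. Put $\kappa=\kappa_1+\kappa_2$.

\begin{lemma}\label{lem:two}
\begin{enumerate}
\item If $\varphi$ is supported in $\Lambda$, then $\kappa(\omega+d\varphi)=\kappa(\omega)$.
\item Let $\theta$ be a real centered Gaussian field vanishing outside $\Lambda$, such that the covariance matrix of $(d\theta_\ell)_\ell$ is at most $\frac\eps4\Id$. Put $W(x,y)=\exp\bigl(\frac12\Var(\theta_x-\theta_y)\bigr)$. Then
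\[
\sum_{\ell,\ell'}\kappa(\ell,\ell')\,W(\ell^+,\ell'^+)\,\omega_\ell\,\overline{\omega_{\ell'}}\le\kappa_*\|\omega\|^2,\qquad \kappa_*=C\eps^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For real $\omega,\varphi$, the change of variables $U\mapsto U^g$ and \eqref{eq:shift} give $Z_a(\omega)=Z_a(\omega-d\varphi)$. This proves (1) in the real case. The complex case follows because the kernel of $\kappa$ is real and symmetric.

To prove (2), let $\zeta_\ell,V_\ell$ be independent variables distributed as in Lemma~\ref{lem:noise}(2), and put $\sigma=(X_1p'+iX_2p')/p'$. Since $X_ap(U)=\EE\,(X_ap')(e^{-\zeta\tau_3}U)$, for $\ell\ne\ell'$ we have
\begin{equation}\label{eq:kappaV}
-\kappa(\ell,\ell')=\operatorname{Re}\EE\bigl[F(e^{\zeta\tau_3}V)\,\sigma(V_\ell)\overline{\sigma(V_{\ell'})}\bigr].
\end{equation}
By the assumption on $\theta$, we can realize $\zeta$ as $\zeta'+d\theta$, where $\zeta'$ is a Gaussian vector and $\zeta',\theta,V$ are independent. Put $g=e^{\theta\tau_3}\in\Gg_\Lambda$ and $V'_\ell=g_{\ell^+}V_\ell\,g_{\ell^+}^{-1}$. By the invariance of $p'$, the variables $\zeta',\theta,V'$ are again independent, and $\sigma(V_\ell)=e^{-i\theta_{\ell^+}}\sigma(V'_\ell)$. Moreover $(e^{\zeta\tau_3}V)^g=e^{\zeta'\tau_3}V'$. Since $F$ is $\Gg_\Lambda$-invariant, the expectation over $\theta$ factors out of \eqref{eq:kappaV}:
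\[
-\kappa(\ell,\ell')=\frac{\Gamma(\ell,\ell')}{W(\ell^+,\ell'^+)},\qquad
\Gamma(\ell,\ell')=\operatorname{Re}\EE\bigl[F(e^{\zeta'\tau_3}V')\,\sigma(V'_\ell)\overline{\sigma(V'_{\ell'})}\bigr].
\]
Define $\Gamma$ on the diagonal by the same formula. As $F\ge0$ and $\EE F(e^{\zeta'\tau_3}V')=1$, the matrix $\Gamma$ is positive semidefinite and $\Gamma(\ell,\ell)\le C\eps^{-2}$. The matrix in (2) is therefore the sum of $-\Gamma$ and a diagonal matrix with entries at most $C\eps^{-2}$.
\end{proof}

\subsection{Vanishing of the stiffness on large scales}

Fix a smooth function $\Phi$ on $\RR^2$ equal to $1$ on $[-4,4]^2$ and to $0$ outside $(-5,5)^2$. For an integer $R\ge1$ put $\varphi_R(x)=\Phi(x/R)$. The goal of this subsection is the following estimate.

\begin{prop}\label{prop:twist}
For every $(B_{8R}\setminus B_R)$-admissible measure,
\[
\sum_{a=1}^3\kappa_a(d\varphi_R)\le\delta(R):=C\eps^{-2}R^{-c\eps}.
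\]
\end{prop}

Let $\Lambda=B_{8R}\setminus B_R$ and $\mathbb A=\{4R\le|x|_\infty\le5R\}$, so that $d\varphi_R$ lives on $\mathbb A$. We use the Fourier transform $\hat\omega(k)=\sum_x\omega(x)e^{-ik\cdot x}$ and the normalized measure $dk$ on $\RR^2/2\pi\ZZ^2$. For a point $k$ of this torus, $|k|$ is the Euclidean distance to $0$.

For $\alpha\in(0,1)$, let $Y$ be the positive integer random variable with generating function $\EE u^Y=1-(1-u)^\alpha$. We have $\PP[Y=n]=\frac\alpha n\prod_{i<n}(1-\frac\alpha i)\le\alpha n^{-1-\alpha}$, whence $\EE Y^{\alpha/2}\le3$. Given $r\ge1$, let $q\in\RR^2$ be, conditionally on $Y$, a centered Gaussian with covariance $2Yr^{-2}\Id$. Then
\begin{equation}\label{eq:qmom}
\EE|q|^\alpha\le Cr^{-\alpha}
\end{equation}
with an absolute constant.

\begin{lemma}\label{lem:split}
Let $\alpha=c\eps$ with $c$ small enough. If $1\le r\le R$ and $\omega$ is supported within distance $R$ of $\mathbb A$, then
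\[
\kappa(\omega)\le\kappa_*r^{-2\alpha}\|\omega\|^2+\EE\bigl[e^{-Y/r^2}\kappa(e^{iq\cdot x}\omega)\bigr].
\]
\end{lemma}

\begin{proof}
Let $u(x)=\exp(-(1+x_1^2+x_2^2)/r^2)$, and let $\theta^0$ be the stationary Gaussian field on $\ZZ^2$ with covariance $-\alpha\log(1-u)=\alpha\sum_{n\ge1}u^n/n$. By Poisson summation, its spectral density at $k$ equals
\[
\alpha\sum_{y\in k+2\pi\ZZ^2}\ \sum_{n\ge1}\frac{\pi r^2}{n^2}\exp\Bigl(-\frac n{r^2}-\frac{r^2|y|^2}{4n}\Bigr)\le C\alpha\min(r^2,|k|^{-2}).
\]
Here we used $\frac n{r^2}+\frac{r^2|y|^2}{8n}\ge\frac{|y|}2$ and $\sum_nn^{-2}e^{-t/n}\le C\min(1,t^{-1})$. So the covariance operators of $\theta^0$ and $d\theta^0$ are bounded by $C\alpha r^2$ and $C\alpha$ respectively.

Let $\chi:\ZZ^2\to[0,1]$ be supported in $\Lambda$, equal to $1$ within distance $R$ of $\mathbb A$, and satisfy $|d\chi|\le1/R$ on every edge. Put $\theta=\chi\theta^0$. Since $d\theta_\ell=\chi_{\ell^+}d\theta^0_\ell+\theta^0_{\ell^-}d\chi_\ell$ and $r\le R$, the covariance of $(d\theta_\ell)$ is at most $C\alpha\Id\le\frac\eps4\Id$. Thus Lemma~\ref{lem:two}(2) applies. On the set $\{\chi=1\}$ we have $W(x,y)=(1-u(x-y))^\alpha/(1-u(0))^\alpha$, and hence
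\[
1=(1-u(0))^\alpha\,W(x,y)+\EE\,u(x-y)^Y=(1-u(0))^\alpha\,W(x,y)+\EE\bigl[e^{-Y/r^2}e^{iq\cdot(x-y)}\bigr].
\]
Take $x=\ell^+$, $y=\ell'^+$, multiply by $\kappa(\ell,\ell')\omega_\ell\overline{\omega_{\ell'}}$, sum over $\ell,\ell'$, and use $1-u(0)\le r^{-2}$.
\end{proof}

Multiplying a slowly varying form by a random plane wave turns a fixed fraction of it into a gradient, which can be removed by Lemma~\ref{lem:two}(1). We now iterate this observation.

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Constant gauge transformations preserve admissibility and can permute $\kappa_1,\kappa_2,\kappa_3$. So it suffices to bound $\kappa(d\varphi_R)$. Lemma~\ref{lem:two}(2) with $\theta=0$ gives $\kappa(\omega)\le\kappa_*\|\omega\|^2$, which settles the case $R<64$. Assume $R\ge64$.

Let $M\ge2$ and $\vartheta\in(\frac12,1)$ be absolute constants to be chosen. Put $r_n=M^{n/\alpha}$, and let $n_*$ be the largest $n$ with $r_n\le R^{1/3}$. Then $\rho_n:=R-\sum_{i=1}^n\lceil r_i^2\rceil\ge R-4R^{2/3}\ge0$ for $n\le n_*$. We claim that for $n\le n_*$ and all $\omega$ supported within distance $\rho_n$ of $\mathbb A$,
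\begin{equation}\label{eq:Hn}
\kappa(\omega)\le\kappa_*\vartheta^n\int\bigl(1+M^n|k|^\alpha\bigr)|\hat\omega(k)|^2\,dk .
\end{equation}
We know this for $n=0$. Assume it for some $n<n_*$, put $r=r_{n+1}$, and let $\omega$ be supported within distance $\rho_{n+1}$ of $\mathbb A$.

Let $T=(\Id-\frac18dd^*)^{\lceil r^2\rceil}$. This operator changes a form by the gradient of a function supported within distance $\lceil r^2\rceil$ of its support. Hence $\kappa(e^{iq\cdot x}\omega)=\kappa(T(e^{iq\cdot x}\omega))$ by Lemma~\ref{lem:two}(1), and \eqref{eq:Hn} applies to the right-hand side. The symbol of $d$ is the vector $\hat d(y)=(1-e^{-iy_1},1-e^{-iy_2})$, and $|\hat d|^2\le8$. Let $\Pi(y)$ be the orthogonal projection of $\CC^2$ onto $\hat d(y)$. The symbol of $T$ satisfies
\begin{equation}\label{eq:T}
|\hat T(y)v|^2=|v|^2-\Bigl(1-\bigl(1-\tfrac18|\hat d(y)|^2\bigr)^{2\lceil r^2\rceil}\Bigr)|\Pi(y)v|^2\le|v|^2-c\,\one\bigl[|y|\ge\tfrac1{2r}\bigr]\,|\Pi(y)v|^2 .
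\end{equation}
Using $|k+q|^\alpha\le|k|^\alpha+|q|^\alpha$, we obtain
\begin{equation}\label{eq:mod}
\kappa(e^{iq\cdot x}\omega)\le\kappa_*\vartheta^n\int\Bigl(|\hat T(k+q)\hat\omega(k)|^2+M^n(|k|^\alpha+|q|^\alpha)|\hat\omega(k)|^2\Bigr)dk .
\end{equation}

Next we show that there is an absolute $c_0\in(0,\frac14]$ such that for all $k$ and all unit vectors $v\in\CC^2$,
\begin{equation}\label{eq:gain}
\EE\bigl[e^{-Y/r^2}|\hat T(k+q)v|^2\bigr]\le1-c_0+c_0(r|k|)^\alpha .
\end{equation}
This is trivial if $|k|>1/r$. Otherwise, condition on $Y$. If $Y\ge r^2$, the first factor is at most $e^{-1}$. If $Y<r^2$, put $t=\sqrt Y/r\in[1/r,1]$. The density of $y=k+q$ on the annulus $\{t/2\le|y|\le t\}$ is at least $ct^{-2}$. Suppose, say, that $|v_1|\ge|v_2|$. On the part of this annulus where $|y_2|\le|y_1|/4$ we have $|\hat d_2(y)|\le|\hat d_1(y)|/2$, and therefore $|\Pi(y)v|^2\ge1/10$. This part has probability at least $c$, so \eqref{eq:gain} follows from \eqref{eq:T}.

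Now insert \eqref{eq:mod} into Lemma~\ref{lem:split}, and use \eqref{eq:qmom}, \eqref{eq:gain} and $r^\alpha=M^{n+1}$. We get
\[
\kappa(\omega)\le\kappa_*\int\Bigl(M^{-2n-2}+\vartheta^n\bigl(1-c_0+CM^{-1}\bigr)+\vartheta^n\bigl(c_0+M^{-1}\bigr)M^{n+1}|k|^\alpha\Bigr)|\hat\omega(k)|^2dk
\]
with an absolute $C$. Note that $M^{-2n-2}\le\vartheta^n/M$. With $\vartheta=1-c_0/2$ and $M$ large, this is \eqref{eq:Hn} for $n+1$.

Finally, apply \eqref{eq:Hn} with $n=n_*$ to $\omega=d\varphi_R$. Since $1+(r_n|k|)^\alpha\le2+R^2|k|^2$ and $\Phi$ is smooth, the integral is at most $C$. Also $\vartheta^{n_*}\le CR^{-c\alpha}$.
\end{proof}

\subsection{Vector observables}

A \emph{vector observable supported in $A\subset\ZZ^2$} is a continuous $\RR^3$-valued function $f(U)$ which depends only on the links with both ends in $A$ and satisfies $f(U^g)=\Ad_gf(U)$ for constant $g$. Let $\|f\|=\max|f|$. Each $S_\ell$ is a vector observable, and the cross product of two vector observables is again one.

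\begin{lemma}\label{lem:contract}
If $f$ is a vector observable supported in $B_R$ and $\nu$ is $B_{8R}$-admissible, then $|\nu(f)|\le\delta(R)\|f\|$.
\end{lemma}

\begin{proof}
Let $\|f\|=1$, $\nu=F\bp\,dU$ and $y=\nu(f)$, and take a unit vector $v$ with $v\cdot y=|y|$. The function $F'=F\cdot(1+v\cdot f)/(1+|y|)$ defines a $(B_{8R}\setminus B_R)$-admissible measure. We compute its stiffness. The transformation $g=e^{t\varphi_R\tau_a}$ preserves $F$ and is constant on $B_R$. By \eqref{eq:shift},
\[
Z_a(t\,d\varphi_R)=\int F'(U^g)\bp(U)\,dU=\frac{1+v\cdot\Ad_{\exp(t\tau_a)}y}{1+|y|}.
\]
Since $\sum_a\mathbf e_a\times(\mathbf e_a\times y)=-2y$, we get $\sum_a\kappa_a(d\varphi_R)=2|y|/(1+|y|)\ge|y|$. Now apply Proposition~\ref{prop:twist}.
\end{proof}

Write $f\equiv_\Lambda f'$ if $\nu(f)=\nu(f')$ for all $\Lambda$-admissible $\nu$. This relation persists when $\Lambda$ is enlarged. It also persists when both sides are multiplied by a continuous $\Gg_\Lambda$-invariant function, since the positive and negative parts of that function can be absorbed into $F$.

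\begin{cor}\label{cor:seed}
Let $C_0$ be a large enough constant, and put $i_0=\lceil C_0\eps^{-1}\log(2/\eps)\rceil$ and $R_0=9^{2i_0}$. For every link $\ell$ there is a vector observable $\tilde S_\ell$ supported in $B=B_{R_0}(\ell^+)$ such that $S_\ell\equiv_B\tilde S_\ell$ and $\|\tilde S_\ell\|\le R_0^{-3}$.
\end{cor}

\begin{proof}
Assume $\ell^+=0$. Given a vector observable $f$ supported in $B_R$, put
\[
\bar f(U)=\frac{\int f(U^g)\bp(U^g)\,dg}{\int\bp(U^g)\,dg},
\]
where $dg$ is the Haar measure of $\Gg_{B_{8R}}$. The factors of $\bp$ coming from links that do not touch $B_{8R}$ cancel, so $\bar f$ is a vector observable supported in $B_{9R}$. It is $\Gg_{B_{8R}}$-invariant, and $\bar f\equiv_{B_{8R}}f$ because $dU$ is gauge invariant. In Lemma~\ref{lem:contract} we may therefore take for $F$ a function of $\bar f$ concentrated near any one of its values. This gives $\|\bar f\|\le\min(1,\delta(R))\|f\|$.

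Starting from $S_\ell$, apply this operation with $R=9^i$ for $i=0,\dots,2i_0-1$. If $C_0$ is large, then $\delta(9^i)\le9^{-8}$ for $i\ge i_0$. The result has norm at most $C\eps^{-1}R_0^{-4}\le R_0^{-3}$.
\end{proof}

By increasing $C_0$, we may assume that $\eps R_0$ exceeds any given constant.

\subsection{From a polynomial bound to exponential decay}\label{subsec:exp}

Iterating Lemma~\ref{lem:contract} gives a decay faster than any power, but not an exponential one. For the latter we use a Ward identity. If a vector observable $f$ is supported in a set $B\subset\Lambda$, then
\begin{equation}\label{eq:ward}
f\equiv_\Lambda\frac12\sum_\ell(d\one_B)_\ell\ f\times S_\ell .
\end{equation}
Indeed, for $g=\exp(t\one_B\tau_a)$ the integral $\int F(U)f(U^g)\bp(U^g)\,dU$ does not depend on $t$. Differentiating with the help of \eqref{eq:shift}, we find $\nu(\mathbf e_a\times f)=\sum_\ell(d\one_B)_\ell\,\nu(S^a_\ell f)$. Taking the cross product with $\mathbf e_a$ and summing over $a$ gives \eqref{eq:ward}.

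\begin{prop}\label{prop:exp}
If $R\ge R_0$ and $\nu$ is $B_R(\ell^+)$-admissible, then $|\nu(S_\ell)|\le e^{-R/R_0}$.
\end{prop}

\begin{proof}
In this proof $\dist$ and $\diam$ are measured in units of $R_0$. Put $\Psi(t)=t+20\sqrt t$ and $\Psi(A)=\Psi(\diam A)$. Call a set $A$ \emph{$\Lambda$-terminal} if $\dist(A,\Lambda^c)\le8\sqrt{\diam A}$. We prove the following statement by induction on $|\Lambda\setminus A|$.

\smallskip
\emph{Let $\Lambda$ and $A$ be finite, $\diam A\ge2$, and let $f$ be a vector observable supported in $A$. Then there are finitely many vector observables $f_i$, supported in $\Lambda$-terminal sets $A_i\supset A$, such that}
\begin{equation}\label{eq:expansion}
f\equiv_\Lambda\sum_if_i,\qquad\sum_i\|f_i\|e^{\Psi(A_i)}\le\|f\|e^{\Psi(A)} .
\end{equation}

If $A$ is terminal, there is nothing to prove. Otherwise, put $t=\diam A$, and apply \eqref{eq:ward} to the set $B\subset\Lambda$ of sites within $\lceil2t^{1/4}R_0\rceil$ lattice units of $A$. The sum has at most $Ct^2R_0^2$ non-zero terms. For each of them, the site $z=\ell^+$ satisfies
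\begin{equation}\label{eq:z}
2t^{1/4}\le\dist(z,A)\le3t^{1/4},\qquad\dist(z,\Lambda^c)\ge5\sqrt t .
\end{equation}
In particular, $B_{R_0}(z)\subset\Lambda':=\Lambda\setminus A$. Apply Corollary~\ref{cor:seed}, and then the induction hypothesis to the pair $(\Lambda',B_{R_0}(z))$. This gives
\[
S_\ell\equiv_{\Lambda'}\sum_if_{\ell,i},\qquad\sum_i\|f_{\ell,i}\|e^{\Psi(A_{\ell,i})}\le CR_0^{-3},
\]
with $\Lambda'$-terminal supports $A_{\ell,i}\supset B_{R_0}(z)$. Since $f$ is $\Gg_{\Lambda'}$-invariant, we conclude that
\begin{equation}\label{eq:merged}
f\equiv_\Lambda\frac12\sum_{\ell,i}(d\one_B)_\ell\ f\times f_{\ell,i}.
\end{equation}

Let $A'$ be one of the sets $A_{\ell,i}$, and put $t'=\diam A'$, $t_-=\min(t,t')$, $t_+=\max(t,t')$. As $A'$ is $\Lambda'$-terminal and contains $z$, we have $2t^{1/4}\le\dist(z,A\cup\Lambda^c)\le t'+8\sqrt{t'}\le9t'$. Hence
\[
t_-\ge t^{1/4}/5 .
\]
We also claim that $\dist(A,A')\le8\sqrt{t_-}$. By \eqref{eq:z} this distance is at most $3t^{1/4}\le8\sqrt t$. If it were larger than $8\sqrt{t'}$, then $A'$ would be within $8\sqrt{t'}$ of $\Lambda^c$. In that case $5\sqrt t\le9t'$ by \eqref{eq:z}, so $3t^{1/4}\le8\sqrt{t'}$, a contradiction.

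It follows that $t''=\diam(A\cup A')$ satisfies $t''\le t_++t_-+8\sqrt{t_-}$. By concavity, $\sqrt{t''}\le\sqrt{t_+}+\frac12\sqrt{t_-}+4$. Therefore
\[
\Psi(A\cup A')\le\Psi(A)+\Psi(A')-2\sqrt{t_-}+80 .
\]
Summing over the terms of \eqref{eq:merged}, we get
\[
\sum_{\ell,i}\|f\times f_{\ell,i}\|\,e^{\Psi(A\cup A_{\ell,i})}\le Ct^2R_0^2\cdot e^{-ct^{1/8}}R_0^{-3}\,\|f\|e^{\Psi(A)}\le\frac C{R_0}\|f\|e^{\Psi(A)}\le\|f\|e^{\Psi(A)} .
\]
Since $|\Lambda\setminus(A\cup A_{\ell,i})|<|\Lambda\setminus A|$, the induction hypothesis applies to each term of \eqref{eq:merged}. This proves \eqref{eq:expansion}.

Now take $\Lambda=B_R(\ell^+)$, $A=B_{R_0}(\ell^+)$ and $f=\tilde S_\ell$. A terminal set of diameter $t$ containing $\ell^+$ satisfies $\Psi(t)\ge t+8\sqrt t\ge R/R_0$. Thus $|\nu(S_\ell)|\le CR_0^{-3}e^{-R/R_0}\le e^{-R/R_0}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proof1}

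We return to Euclidean distances. Let $\nu$ be the measure from Lemma~\ref{lem:rep}. If a link $\ell'$ does not touch $B_R(\ell^+)$, the positive and negative parts of $S^3_{\ell'}$ can be absorbed into the density. For $R\ge R_0$, Proposition~\ref{prop:exp} then gives $|\nu(S^3_\ell S^3_{\ell'})|\le C\eps^{-1}e^{-R/R_0}$. Together with the trivial bound $|J_e|\le1$, this shows that for all edges $e,e'$ of $G$,
\[
|\EE_\lambda[J_eJ_{e'}]|\le R_0^2\,e^{-\dist(e,e')/2R_0}.
\]

Given $u,v$, move them slightly inside their faces so that they are distinct and the line through them avoids the vertices. Compute $h(u)$ and $h(v)$ along the two disjoint rays of this line. A unit piece of a ray crosses at most $C$ edges, so by \eqref{eq:Nh},
\begin{equation}\label{eq:Nuv}
\EE_\lambda N(u,v)\le CR_0^4\,e^{-|u-v|/2R_0}.
\end{equation}
This proves (2) for any $\xi\ge R_0^5$. By the definition of $R_0$, the number $\xi$ in the theorem satisfies this inequality if $C$ is large.

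Near the midpoint of each edge, mark one point on either side of it. A loop passing through $e$ and $e'$ surrounds a marked point of $e$ and a marked point of $e'$. A loop through $e$ of diameter at least $R$ contains an edge $e'$ with $\dist(e,e')\ge R/2-2$. Summing \eqref{eq:Nuv} over such edges, we bound the probability in (1) by $R_0^7e^{-R/8R_0}$. A probability can only increase when raised to the power $1/\log_2(R_0^7)$, and (1) follows.

For (3), let $\bar h$ be the average of $h$ over the circle of radius $\xi^2$ around $u$. By (2), $\EE_\lambda\bar h^2\le C$. Averaging the increments of $h$ over the radii, we get $h(u)-\bar h=J(\omega)$, where $|\omega_e|\le C/(1+\dist(u,e))$ and $\omega_e=0$ for $\dist(u,e)>\xi^2$. Lemma~\ref{lem:gd} gives $\EE_\lambda(h(u)-\bar h)^2\le C\lambda^{-1}\log\xi$. This proves (3), after an increase of $C$ which does not affect (1) and (2). \qed

\section{Persistence of macroscopic loops at weak coupling}\label{sec:rg}

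In this section $\Omega=\{1,\dots,L\}^2$ with $L$ even, and all weights are equal to $1$. We deduce Theorem~\ref{thm:lower} from the following comparison, which says that macroscopic height covariances do not feel the interaction when $|\lambda|\log L$ is small.

\begin{prop}\label{prop:compare}
There is $c>0$ such that the following holds for every $\eta>0$. If $|\lambda|\le c/\log L$, and $\omega,\omega'$ are functions on the edges of $\Omega$ bounded by $1/L$ whose supports are at distance at least $\eta L$, then
\[
\bigl|\EE_\lambda[J(\omega)J(\omega')]-\EE_0[J(\omega)J(\omega')]\bigr|\le C_\eta|\lambda|\log L .
\]
\end{prop}

We will show that the covariance is a bounded analytic function of $z=e^\lambda-1$ in a disc of radius $c/\log L$. The plan is as follows.
\begin{enumerate}
\item In Section~\ref{subsec:grass} we write the model as a Grassmann integral and split its covariance into $O(\log L)$ scales.
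\item In Section~\ref{subsec:step} we integrate one scale. The only terms that can grow are the quadratic ones.
\item In Section~\ref{subsec:quad} we rewrite these terms using discrete derivatives, which stops their growth.
\item In Section~\ref{subsec:flow} we sum over the scales, and in Section~\ref{subsec:proof2} we deduce the theorem.
\end{enumerate}

\subsection{Grassmann representation and decomposition into scales}\label{subsec:grass}

For $f:\Omega\to\CC$, extended by zero, put $\partial_\mu f(x)=f(x+\mathbf e_\mu)-f(x-\mathbf e_\mu)$, and let $\Dd=\partial_1+i\partial_2$. The white-black block of $\Dd$ is the Kasteleyn matrix $K(w,b)=b-w$ used in \cite{BI}. Take anticommuting variables $\psi_{x,\sigma}$, $x\in\Omega$, $\sigma=1,2$. Let $\langle\cdot\rangle$ be the Gaussian expectation whose only non-zero pairings are $\langle\psi_{w,\sigma}\psi_{b,\sigma}\rangle=\Dd^{-1}(b,w)$. For $e=wb$ put $n_{e,\sigma}=K(w,b)\psi_{w,\sigma}\psi_{b,\sigma}$. By Kenyon's formula for local statistics \cite{Ken97}, the expectation of a product of distinct $n_{e,\sigma}$ is the $\PP_0$-probability that $e\in D_\sigma$ for all its factors.

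Let $\upsilon=c_1/\log L$, with a small constant $c_1$, and let $z\in\CC$, $|z|\le\upsilon$. Let $s,s'$ be commuting variables with $s^2=s'^2=0$, and put
\[
V_0=\sum_e\Bigl(z\,n_{e,1}n_{e,2}+\upsilon L\,(s\omega_e+s'\omega'_e)(n_{e,1}-n_{e,2})\Bigr).
\]
Each summand has square zero. Expanding the exponential, and using that $J_e=0$ for $e\in D_1\cap D_2$ and the symmetry $D_1\leftrightarrow D_2$, we get
\begin{equation}\label{eq:gen}
\langle e^{V_0}\rangle=\EE_0\Bigl[(1+z)^{|D_1\cap D_2|}\bigl(1+\upsilon^2L^2ss'J(\omega)J(\omega')\bigr)\Bigr].
\end{equation}

We use a finite range decomposition by polynomials, in the manner of \cite{Bau}. Define $P_n$ by $P_n(16\sin^2\theta)=\bigl(\frac{\sin n\theta}{n\sin\theta}\bigr)^4$. It is a polynomial of degree $2(n-1)$, with $P_1=1$, $P_n(0)=1$, and $0\le P_n(t)\le C(1+n\sqrt t)^{-4}$ on $[0,8]$. Let $L_j=16^j$, and let $j_*$ be the largest $j$ with $L_j\le L$. Then $\Dd^{-1}=\sum_{j=0}^{j_*}G_j$, where
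\[
G_j=\Dd^{-1}(P_{L_j}-P_{L_{j+1}})(\Dd\Dd^*)\quad(j<j_*),\qquad G_{j_*}=\Dd^{-1}P_{L_{j_*}}(\Dd\Dd^*).
\]

\begin{lemma}\label{lem:gram}
For $j<j_*$, the operator $G_j$ is a polynomial in $\partial_1,\partial_2$ of degree less than $64L_j$. For all $j\le j_*$ it has range less than $64L_j$, and $G_j(b,w)$ is the scalar product of vectors $u_b,u_w$ which satisfy
\[
\|u_x\|^2\le CL_j^{-1},\qquad\|u_{x+\mathbf e_\mu}-u_{x-\mathbf e_\mu}\|^2\le CL_j^{-3},\qquad x\in\Omega,
\]
where $u=0$ outside $\Omega$.
\end{lemma}

\begin{proof}
The operators $\partial_1,\partial_2$ commute and are antisymmetric, so $\Dd^*=-\partial_1+i\partial_2$ commutes with $\Dd$. The claims on the degree and the range follow, since $P_{L_j}-P_{L_{j+1}}$ vanishes at $0$ and $L<16L_{j_*}$.

The function $x\mapsto i^x\sin\frac{\pi nx}{L+1}$ is an eigenfunction of the one-dimensional operator $\partial$ with eigenvalue $2i\cos\frac{\pi n}{L+1}$. As $L$ is even, products of such functions give an orthonormal basis $f_k$, indexed by pairs $k$ of odd integers with $|k_\mu|<L$, such that $|f_k|\le C/L$ and the eigenvalue of $\partial_\mu$ has modulus comparable to $|k_\mu|/L$. The eigenvalue $g_k$ of $G_j$ satisfies $|g_k|\le C(L/|k|)(1+L_j|k|/L)^{-4}$. Take $u_x=(|g_k|^{1/2}f_k(x))_k$, with the phase of $g_k$ inserted when $x$ is black. The two squared norms are at most $CL^{-2}\sum_k|g_k|$ and $CL^{-4}\sum_k|k|^2|g_k|$, which gives the result.
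\end{proof}

Let $\sE_j$ denote the substitution $\psi\mapsto\psi+\psi'$ followed by the Gaussian expectation over $\psi'$ with covariance $G_j$. Then $\langle\cdot\rangle$ is $\sE_{j_*}\cdots\sE_0$ evaluated at $\psi=0$.

\subsection{Integration of one scale}\label{subsec:step}

We suppress the index $\sigma$. We work with formal monomials in the following \emph{letters}: $\psi_x$, of dimension $1$; $\partial_\mu\psi_x$, of dimension $3$; and $s,s'$, of dimension $2$. Letters of the first two kinds anticommute and are called \emph{fields} located at $x\in\Omega$. The \emph{value} of a formal expression is obtained by substituting $\partial_\mu\psi_x=\psi_{x+\mathbf e_\mu}-\psi_{x-\mathbf e_\mu}$, with $\psi=0$ outside $\Omega$. Accordingly, $\partial_\mu\psi_x$ has the color opposite to that of $x$. All our monomials contain equally many black and white fields, so they commute and have even total dimension. Wick's rule defines $\sE_j$ on formal monomials, consistently with their values.

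For a monomial $\sm$ of dimension $d$ with $n$ fields, put $|\sm|_j=H^n4^{-jd}$, and extend $|\cdot|_j$ to polynomials as a weighted $\ell^1$ norm. This norm is submultiplicative. Fix the constant $H$ so large that the vector attached to each field by Lemma~\ref{lem:gram} has norm at most $0.01$ times the norm $|\cdot|_j$ of that field. By Gram's inequality, the expectation of a product of fields $\psi'$ is bounded by the product of the norms of their vectors. Since $4^{-d}+0.01\le0.3^d$ for $d=1,2,3$, we get
\begin{equation}\label{eq:lin}
|\sE_j\sm|_{j+1}\le0.3^{d}\,|\sm|_j\quad\text{for every monomial $\sm$ of dimension $d$}.
\end{equation}
In particular, $|\sE_j\sm|_{j+1}\le\frac1{512}|\sm|_j$ if $d\ge6$.

A \emph{term} is a pair $(X,a\sm)$ with $a\in\CC$ and a non-empty \emph{support} $X\subset\Omega$. We require that $X$ contain the locations of the fields of $\sm$, meet the support of $\omega$ if $\sm$ contains $s$, and meet the support of $\omega'$ if $\sm$ contains $s'$. A \emph{potential} is a formal sum of terms, in which terms with the same $X$ and $\sm$ are collected. Let $t(X)$ be the least number of edges in a connected subgraph of $\ZZ^2$ containing $X$. Partition $\ZZ^2$ into squares of side $L_j$, called \emph{$j$-blocks}, so that each $(j+1)$-block consists of $256$ $j$-blocks. Define
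\[
\|V\|_{j,\rho}=\max_{j\text{-blocks }B}\ \sum_{(X,a\sm):\ X\cap B\ne\emptyset}|a\sm|_j\,e^{t(X)/\rho},\qquad\|V\|_j=\|V\|_{j,L_j}.
\]
If all terms of $V$ have dimension $4$, then $\|V\|_{j+1,\rho}\le\|V\|_{j,\rho}$. We regard $V_0$ as a potential whose supports are edges. Its terms have dimension $4$, and $\|V_0\|_0\le C\upsilon$.

The map $\sE_j$ acts on potentials without changing supports. We also put
\[
\Nn_j(V)=\sum_{n\ge2}\frac1{n!}\,\sE_j^T(\underbrace{V;\dots;V}_n),
\]
where $\sE_j^T$ is the joint cumulant, and the cumulant of $n$ terms is given the union of their supports.

\begin{lemma}\label{lem:step}
If $\|V\|_j\le c$, then $\|\Nn_j(V)\|_{j+1,2L_j}\le C\|V\|_j^2$, and the values satisfy $\sE_je^V=\exp(\sE_jV+\Nn_j(V))$.
\end{lemma}

\begin{proof}
Given terms $(X_i,a_i\sm_i)$, $1\le i\le n$, let $\Gamma$ be the graph in which $i\sim i'$ if $\dist(X_i,X_{i'})\le100L_j$. By Lemma~\ref{lem:gram}, the moments $\sE_j\prod_{i\in I}\sm_i$ factorize over the $\Gamma$-components of $I$. We follow the cumulant bound of \cite[Chapter~9]{FMN}. Inserting the factorization into the moment-cumulant formula gives
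\[
\sE_j^T(\sm_1;\dots;\sm_n)=\sum_\pi\phi(\Gamma/\pi)\prod_{I\in\pi}\sE_j\prod_{i\in I}\sm_i .
\]
Here $\pi$ runs over partitions into $\Gamma$-connected parts, and $\phi(\Gamma/\pi)$ is the sum of $(-1)^{\#\text{edges}}$ over connected spanning subgraphs of the quotient graph. By Penrose's inequality, $|\phi(\Gamma/\pi)|$ is at most the number of spanning trees of $\Gamma/\pi$. Such a tree, completed by spanning trees of the parts, gives a spanning tree of $\Gamma$ with two-colored edges, from which it and $\pi$ can be recovered. Hence, by \eqref{eq:lin},
\[
|\sE_j^T(\sm_1;\dots;\sm_n)|_{j+1}\le2^{n-1}\,\#\{\text{spanning trees of }\Gamma\}\prod_i|\sm_i|_j .
\]

If $\Gamma$ is connected, then $t(\bigcup X_i)\le\sum t(X_i)+CnL_j$. At most $C(1+t(X)/L_j)$ $j$-blocks lie within distance $100L_j$ of $X$, and the $d$-th power of this number is at most $C^dd!\,e^{t(X)/2L_j}$. Fix a labelled tree with degrees $d_i$, and a root whose support is required to meet a given $(j+1)$-block. Summing over the terms from the leaves to the root, we get at most $C^n\|V\|_j^n\prod d_i!$. There are $(n-2)!/\prod(d_i-1)!$ trees with these degrees, at most $4^n$ degree sequences, and $\prod d_i\le4^n$. So the $n$-th summand of $\Nn_j(V)$ has norm at most $(C\|V\|_j)^n$. This proves the bound. The identity holds for $yV$ as a power series in $y$, and hence at $y=1$.
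\end{proof}

\subsection{Quadratic terms}\label{subsec:quad}

Call a term \emph{relevant} if its monomial is $\psi_w\psi_b$, with $w$ white and $b$ black. All other terms containing fields have dimension at least $4$. We eliminate relevant terms using reflections in the bulk and the vanishing of $\psi$ outside $\Omega$ near the sides. For a similar use of the boundary condition, see \cite{AGG}.

Let $\iota$ be the reflection in a line $\{x_\mu=n\}$, $n\in\ZZ$. Let it act by $\psi_x\mapsto(-1)^{x_\mu}\psi_{\iota x}$, and accordingly on the letters $\partial_1\psi_x,\partial_2\psi_x$. Then $\iota n_{e,\sigma}=n_{\iota e,\sigma}$. Call a set \emph{$(j,\mu)$-deep} if $100L_j<x_\mu<L+1-100L_j$ for all its points $x$. Call a potential \emph{$j$-symmetric} if the following holds for both $\mu$ and all such $\iota$: whenever $X$ and $\iota X$ are $(j,\mu)$-deep, $\iota$ maps the terms without $s,s'$ that have support $X$ to those that have support $\iota X$. A $j$-symmetric potential is $(j+1)$-symmetric, and $V_0$ is $0$-symmetric.

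If $V$ is $j$-symmetric and $j<j_*$, then so is $\sE_jV+\Nn_j(V)$. Indeed, its terms with support $X$ are determined by the terms of $V$ supported inside $X$ and by the values of $G_j$ within distance $1$ of $X$. For deep $X$, these values do not feel the sides $x_\mu=0,L+1$. Only powers $\partial_\mu^k$ with $k\equiv b_\mu-w_\mu\pmod2$ contribute to $G_j(b,w)$, and so $G_j(\iota b,\iota w)=(-1)^{b_\mu+w_\mu}G_j(b,w)$ there.

We now define a linear map $\Cc_j$ on potentials. It deletes the terms without fields, and keeps the other terms that are not relevant. For a relevant term $(X,a\psi_w\psi_b)$, let $\mu$ be the unique direction in which $b_\mu-w_\mu$ is odd. Let $\iota$ be the reflection in $\{x_\mu=w_\mu\}$, and put $\tilde X=X\cup\iota X\cup[b,\iota b]$.
\begin{itemize}
\item If $\tilde X$ is $(j,\mu)$-deep, we call the term \emph{inner}. We replace it by $\frac a2\psi_w(\psi_b-\psi_{\iota b})$ with support $\tilde X$, writing the difference as a telescoping sum of letters $\pm\partial_\mu\psi_y$, $y\in[b,\iota b]$.
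\item Otherwise we call the term \emph{outer}. Of the lines $x_\mu=0$ and $x_\mu=L+1$, take the one closer to $w$. Exactly one of $w,b$ is at even distance from it. We write the corresponding field as a telescoping sum of letters $\pm\partial_\mu\psi_y$ along the perpendicular segment to that line, and add the part of this segment in $\Omega$ to the support.
\end{itemize}
In both cases the new terms have two fields and dimension $4$.

\begin{lemma}\label{lem:conv}
\begin{enumerate}
\item If $V$ is $j$-symmetric, then so is $\Cc_jV$, and the value of $V-\Cc_jV$ is the sum of the terms of $V$ without fields.
\item If $Q$ consists of relevant terms, $\rho\le2L_j$ and $n\ge j+1$, then
\[
\|\Cc_jQ\|_n\le C\Bigl(\frac\rho{L_j}+\frac{L_j}{L_n}\Bigr)\|Q\|_{j+1,\rho}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Outer terms keep their values. By symmetry, inner terms come in pairs $(X,a\psi_w\psi_b)$, $(\iota X,-a\psi_w\psi_{\iota b})$, and each pair keeps its value.

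Consider the rule in direction $\mu$. It commutes with reflections in the other direction and does not change the projection of the support to that direction. So it preserves the symmetry in the other direction. For reflections in direction $\mu$, note that outer terms produce supports which are not $(j,\mu)$-deep. The new terms with a given deep support come from all the relevant terms for which $\tilde X$ equals that support, and the inner rule commutes with reflections.

(2) Write $t=t(X)$, and note that $L_{j+1}\ge8\rho$. An inner term is replaced by at most $t$ terms, with $t(\tilde X)\le4t$. For an outer term, $w$ is within $t+100L_j$ of the chosen line. So it is replaced by at most $2t+100L_j$ terms, and their support $X'$ satisfies $t(X')\le3t+100L_j$. Each new monomial has norm $L_{j+1}^{-1}|\psi_w\psi_b|_{j+1}$ at scale $j+1$.

If the new support meets a $(j+1)$-block $B$, then $X$ meets a block $B'$ with $\dist(B,B')\le2t+100L_j$. We pay for the sum over $B'$ using $1\le Ce^{t/L_{j+1}}e^{-\dist(B,B')/2L_{j+1}}$. Since
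\[
\frac t{L_{j+1}}\,e^{5t/L_{j+1}}\le C\frac\rho{L_j}\,e^{t/\rho},\qquad
\frac{2t+100L_j}{L_{j+1}}\,e^{(4t+100L_j)/L_{j+1}}\le Ce^{t/\rho},
\]
the inner and outer contributions have norms $\|\cdot\|_{j+1}$ at most $C(\rho/L_j)\|Q\|_{j+1,\rho}$ and $C\|Q\|_{j+1,\rho}$ respectively. The norm of the inner contribution does not increase with $n$, because its dimension is $4$.

For the outer contribution and $n>j+1$, each support $X'$ meets a $(j+1)$-block $B'$ at the boundary of $\Omega$. If it also meets an $n$-block $B$, then
\[
e^{t(X')/L_n}\le e^{t(X')/L_{j+1}}\,e^{-\dist(B,B')/2L_{j+1}}.
\]
The sum of the last factor over the boundary blocks $B'$ is at most $CL_n/L_{j+1}$, whereas the norms of the monomials are multiplied by $(L_{j+1}/L_n)^2$. This gives the factor $L_j/L_n$.
\end{proof}

\subsection{Summation over the scales}\label{subsec:flow}

Put $\Ll_j=\Cc_j\sE_j$. The linear part of the flow is bounded uniformly in the number of steps.

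\begin{lemma}\label{lem:linear}
If all terms of $W$ contain fields and have dimension at least $4$, then $\|\Ll_{n-1}\cdots\Ll_iW\|_n\le C\|W\|_i$ for $i\le n\le j_*$.
\end{lemma}

\begin{proof}
Put $W_i=W$. For $j\ge i$, split the terms of $\sE_jW_j$ containing fields into the relevant ones, $Q_j$, and the others, $W_{j+1}$. A term of dimension $4$ contributes only itself to $W_{j+1}$, and $|\sm|_{j+1}=\frac1{256}|\sm|_j$ for it. For terms of dimension at least $6$ we use \eqref{eq:lin}. Since supports do not change, we obtain
\[
\|W_j\|_{j,L_i}\le\|W\|_i,\qquad\|Q_j\|_{j+1,L_i}\le C\|W\|_i .
\]
The terms of $\Cc_jQ_j$ have two fields and dimension $4$, so the later maps $\Ll$ leave them unchanged. Thus $\Ll_{n-1}\cdots\Ll_iW=W_n+\sum_{j=i}^{n-1}\Cc_jQ_j$. Apply Lemma~\ref{lem:conv}(2) with $\rho=L_i$, and note that $\sum_{j=i}^{n-1}(L_i/L_j+L_j/L_n)\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
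Define $V_{j+1}=\Ll_jV_j+\Cc_j\Nn_j(V_j)$ for $j<j_*$. Then
\[
V_n=\Ll_{n-1}\cdots\Ll_0V_0+\sum_{j<n}\Ll_{n-1}\cdots\Ll_{j+1}\,\Cc_j\Nn_j(V_j).
\]
As long as the norms stay small, Lemmas~\ref{lem:step}, \ref{lem:conv}(2) and~\ref{lem:linear} give
\[
\|V_n\|_n\le C_1\upsilon+C_1\sum_{j<n}\|V_j\|_j^2 .
\]
Since $\upsilon j_*\le c_1$, for small $c_1$ we obtain by induction that $\|V_n\|_n\le2C_1\upsilon$ for all $n\le j_*$. Also by induction, $V_j$ is $j$-symmetric. Let $E_j$ be the sum of the terms of $\sE_jV_j+\Nn_j(V_j)$ without fields. By Lemmas~\ref{lem:step} and~\ref{lem:conv}(1),
\begin{equation}\label{eq:free}
\langle e^{V_0}\rangle=\exp(E_0+\dots+E_{j_*}).
\end{equation}

Let $V_j'$ be the part of $V_j$ containing $ss'$. Its terms contain fields, so they have dimension at least $6$. By \eqref{eq:lin} we have $\|V'_{j+1}\|_{j+1}\le\frac12\|V'_j\|_j+C\upsilon^2$. As $V_0'=0$, it follows that $\|V'_j\|_j\le C\upsilon^2$. Hence the terms of $E_j$ with monomial $ss'$ have norm $\|\cdot\|_{j+1,2L_j}$ at most $C\upsilon^2$. Their supports satisfy $t(X)\ge\eta L$. Moreover, $|ss'|_{j+1}=L_{j+1}^{-2}$, and $\Omega$ meets at most $C(L/L_j)^2$ blocks. So the coefficient of $ss'$ in $\sum_jE_j$ is bounded by
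\[
C\upsilon^2L^2\sum_{j\le j_*}e^{-\eta L/2L_j}\le C_\eta\upsilon^2L^2 .
\]

Compare \eqref{eq:gen} with \eqref{eq:free}. We see that $\EE_0(1+z)^{|D_1\cap D_2|}$ has no zeros in the disc $|z|\le\upsilon$, and that the rational function
\[
\frac{\EE_0\bigl[(1+z)^{|D_1\cap D_2|}J(\omega)J(\omega')\bigr]}{\EE_0(1+z)^{|D_1\cap D_2|}}
\]
is bounded by $C_\eta$ in this disc. At $z=e^\lambda-1$ it equals $\EE_\lambda[J(\omega)J(\omega')]$. The Schwarz lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{subsec:proof2}

Let $\eta>0$ be small and $r=\lceil\eta L\rceil$. Take four discs of radius $r$, the first centered at the center of $\Omega$ and each of the others obtained from the previous one by the shift $4r\mathbf e_1$. Let $h_i$ be the average of $h$ over the faces whose centers lie in the $i$-th disc. Summing increments along horizontal segments, we write $h_1-h_2=J(\omega)$ and $h_3-h_4=J(\omega')$. Here $\omega,\omega'$ are bounded by $C/r$, each is supported on $O(r^2)$ edges, and their supports are at distance at least $r$.

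We first evaluate the covariance at $\lambda=0$. For distinct edges $e=wb$ and $e'=w'b'$,
\begin{equation}\label{eq:JJ}
\EE_0[J_eJ_{e'}]=-2K(w,b)K(w',b')\,\Dd^{-1}(b,w')\,\Dd^{-1}(b',w).
\end{equation}
Within distance $L/4$ of the center, $\Dd^{-1}$ differs from the full-plane inverse Kasteleyn matrix by $O(1/L)$. Indeed, for $n=\lfloor L/20\rfloor$ the polynomial $\Dd^{-1}(1-P_n)(\Dd\Dd^*)$ has the same entries there as in the plane. The entries of $\Dd^{-1}P_n(\Dd\Dd^*)$ are $O(1/L)$, by the proof of Lemma~\ref{lem:gram} in the square and by the corresponding Fourier integral in the plane. Since the full-plane inverse is $O(1/|b-w|)$, substituting it into \eqref{eq:JJ} changes $\EE_0[J(\omega)J(\omega')]$ by $O(r/L)$.

In the plane, the classical computation of height covariances \cite{Ken00,Ken01,dT} gives, for points $u_i$ in our discs,
\[
\EE\bigl[(h(u_1)-h(u_2))(h(u_3)-h(u_4))\bigr]=-\frac1{\pi^2}\log\frac{|u_1-u_3||u_2-u_4|}{|u_1-u_4||u_2-u_3|}+o(1),\qquad r\to\infty .
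\]
Averaging over the discs and using the mean value property, we get
\[
\EE_0[(h_1-h_2)(h_3-h_4)]=-\frac1{\pi^2}\log\frac43+O(\eta)+o(1),\qquad L\to\infty .
\]
Fix $\eta$ so small that this is at most $-0.02$ for all large $L$. By Proposition~\ref{prop:compare}, applied to constant multiples of $\omega$ and $\omega'$, there is $c>0$ such that $\EE_\lambda[(h_1-h_2)(h_3-h_4)]\le-0.01$ whenever $|\lambda|\le c/\log L$.

By \eqref{eq:Nh}, for $i\ne i'$ the number $\EE_\lambda[h_ih_{i'}]$ is an average of $\EE_\lambda N(u,v)$ over pairs with $|u-v|\ge r$. So it is nonnegative and does not exceed the expected number of loops of diameter at least $r$. Therefore
\[
0.01\le\EE_\lambda[h_1h_4]+\EE_\lambda[h_2h_3]\le2\,\EE_\lambda\#\{\text{loops of diameter at least }\eta L\},
\]
and the theorem follows. \qed

\end{document}
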